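\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{notation}[theorem]{\indent\sc Notation}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ud}{\overline{\delta}}
\newcommand{\ld}{\underline{\delta}}

\title{Ray class towers over cyclotomic fields\\ and Fermat quotients of units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\ell\geq5$ be a prime, $n=(\ell-1)/2$ and $k=\Q(e^{2\pi i/\ell})$.
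Whether special values of Siegel modular functions fill out the tower of ray class fields of $k$ modulo $2p^\mu$ depends on the rank $d_\ell(p)$ of the Fermat quotients of the units of $k$.
Koo and Yoon conjectured that $d_\ell(p)=n-1$ for almost all $p$, which amounts to Gras's $p$-rationality conjecture for $k$.
We prove unconditionally that $d_\ell(p)=n-1$ for a positive proportion of the primes $p$ whenever $n$ is prime and $\ell\geq587$.
We also prove that $d_\ell(p)\geq\sqrt{\ell}/\log\ell$ for every $\ell$, and $d_\ell(p)\geq\ell^{1-\varepsilon}$ for a set of $\ell$ of density one, outside a set of $p$ whose upper density tends to $0$ as $\ell$ grows.
\end{abstract}

\section{Introduction}

Hilbert's 12th problem calls for analytic functions whose special values generate the abelian extensions of a number field.
For a CM-field the natural candidates are the Siegel modular functions, and Shimura's reciprocity law (\cite{Shimura}) identifies the class fields generated by their values at a CM-point.
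When the degree exceeds $2$, these are in general smaller than the ray class fields, and the difference depends on congruences satisfied by units.
Komatsu (\cite{Komatsu}) studied such class fields over $\Q(e^{2\pi i/5})$, and Koo and Yoon (\cite{KY}) treated all cyclotomic fields of odd prime conductor.

Let $\ell\geq5$ be a prime, $\zeta=e^{2\pi i/\ell}$, $k=\Q(\zeta)$ and $n=(\ell-1)/2$.
For a prime $p>\ell$ let $k_\mu$ be the ray class field of $k$ modulo $2p^\mu$.
Koo and Yoon introduced the part $K_\mu$ of $k_{\mu+1}/k_\mu$ which complex multiplication reaches.
Apart from finitely many $p$, their criterion \cite[Corollary 4.6]{KY} says that $K_\mu=k_{\mu+1}$ for all $\mu$ exactly when
\begin{equation}\label{conj}
d_\ell(p)=n-1.
\end{equation}
Here $d_\ell(p)\leq n-1$ is the dimension of the $\F_p$-space of Fermat quotients of the units of $k$ (\S\ref{Fermat}).
They conjectured that (\ref{conj}) holds for almost all $p$ (\cite[Remark 4.7]{KY}).
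For large $p$, condition (\ref{conj}) also means that $k$ is \textit{$p$-rational}, that is, the maximal pro-$p$ extension of $k$ unramified outside $p$ has a free pro-$p$ Galois group.
Gras (\cite[Conjecture 8.11]{Gras}) conjectured that every number field is $p$-rational for all large $p$.

This is a problem of Wieferich type, and even the inequality $d_\ell(p)\geq1$ is hard to establish for infinitely many $p$.
Following Silverman (\cite{Silverman}), Maire and Rougnant (\cite{MR}) obtained it for $\gg\log X$ primes $p\leq X$, assuming the $abc$-conjecture for number fields.
The first unconditional results are very recent.
Bachmann (\cite{Bachmann}), adapting a determinant method of Matsusaka, showed that there are infinitely many non-Wieferich primes to base $2$, and \cite{Third} gives a proportion greater than one third.
Nishibuchi (\cite{Nishibuchi}) showed that at least $4.07\%$ of the primes are not Wall--Sun--Sun primes, which is (\ref{conj}) for $\ell=5$ and these primes.
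We know of no unconditional result of this kind in the literature for any $\ell\geq7$.

In this paper we prove the following statements, all without hypothesis.
We write $\ud$ and $\ld$ for the upper and lower natural densities within the set of primes.
\begin{itemize}
\item[(A)] For every $\ell$ and every integer $r$ with $1\leq r\leq n$,
\[
\ud\{p\mid d_\ell(p)<r\}\leq\frac{8(4r^2-1)\log(36r\ell)}{\ell-1}.
\]
In particular $d_\ell(p)\geq\sqrt\ell/\log\ell$ outside a set of upper density $O(1/\log\ell)$ (Theorem \ref{all}).
\item[(B)] For every $\varepsilon>0$ we have $\ud\{p\mid d_\ell(p)<\ell^{1-\varepsilon}\}\to0$ as $\ell\to\infty$ through a set of primes of density one (Corollary \ref{almost}).
There are also a constant $c>0$ and infinitely many $\ell$ such that $\ld\{p\mid d_\ell(p)\geq c\ell\}>0$ (Corollary \ref{linear}).
\item[(C)] If $n$ is prime, then
\[
\ld\{p\mid d_\ell(p)=n-1\}\geq\kappa_\ell:=\frac{\phi(n-1)}{n-1}-\frac{24\log(36\ell)}{\ell-1},
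\]
and $\kappa_\ell>0$ for $\ell\geq587$ (Theorem \ref{safe}).
So for these $\ell$ and a positive proportion of the primes $p$, the field $k$ is $p$-rational and all the ray class fields $k_\mu$ are generated over $k_1$ by special values of Siegel modular functions (Corollary \ref{final}).
\end{itemize}
The full conjecture remains open.
For a fixed $\ell$ our exceptional sets are small but are not shown to have density zero, and it is not known that $n$ is prime for infinitely many $\ell$.

In Section \ref{Fermat} we turn linear relations among Fermat quotients into polynomial relations modulo $p$ among logarithms, valid to order $p$ at all the primitive $\ell$th roots of unity.
In Section \ref{Hankel} we show that these relations make a nonzero Hankel determinant divisible by a large power of $p$.
Playing such divisibility against the size of one integer is also the strategy of \cite{Bachmann}, \cite{Nishibuchi} and \cite{Third}, and of work on pseudo-polynomials such as \cite{Delaygue}.
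The differential equation of the truncated logarithm was exploited in \cite{HB96}, and the Wronskian argument for non-vanishing is that of Siegel and Shidlovskii (\cite{Shidlovskii}).
Our gain comes from interpolating at $\ell-1$ points of small discriminant.
For fixed logarithms, a matrix that detects the primes up to $X$ then has entries of size only $\exp(O(X\ell^{-1}\log\ell))$.
In Section \ref{Units} we combine this with the Galois action and Minkowski's theorem, and in Section \ref{Construction} we return to class fields.

\begin{notation}
Throughout, $\ell$, $\zeta$, $k$ and $n$ are as above, and $p$ is a prime greater than $\ell$.
We let $\OO=\Z[\zeta]$, $\OO_p=\OO\otimes\Z_p$ and $E=\OO^\times$.
The automorphism $\zeta\mapsto\zeta^a$ of $k$ is $\varphi_a$, and $\Phi_m$ is the $m$th cyclotomic polynomial.
We write $\phi(m)$ and $\lambda(m)$ for the order and the exponent of $(\Z/m\Z)^\times$, and $\ord_m(p)$ for the order of $p$ in this group.
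The number of distinct prime factors of $m$ is $\omega(m)$.
\end{notation}

\section{Fermat quotients}\label{Fermat}

For $u\in\OO_p^\times$ we define the \textit{Fermat quotient} $q_p(u)\in\OO/p\OO$ by
\[
u^p\equiv u^{\varphi_p}\big(1+p\,q_p(u)\big)\pmod{p^2}.
\]
The map $q_p$ is a homomorphism which commutes with $\Gal(k/\Q)$ and vanishes on roots of unity, and
\begin{equation}\label{principal}
q_p(1+py)=-y^{\varphi_p}\qquad(y\in\OO_p).
\end{equation}
We put $d_\ell(p)=\dim_{\F_p}q_p(E)$.
It is at most $n-1$ by Dirichlet's unit theorem.
As in \cite{KY}, let $S_\mu=\{a\in k^\times\mid a\equiv1\pmod{2p^\mu}\}$ and $H_\mu=S_{\mu+1}(S_\mu\cap E)$.
The conjecture in \cite{KY} is stated for $H_1/S_2$, and the following standard lemma translates it.

\begin{lemma}\label{dictionary}
\begin{itemize}
\item[\textup{(i)}] If $p$ does not divide $|(\OO/2\OO)^\times|$, then $H_1/S_2\cong q_p(S_1\cap E)=q_p(E)$.
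\item[\textup{(ii)}] If $p$ does not divide the class number of $k$, then $k$ is $p$-rational if and only if $d_\ell(p)=n-1$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By (\ref{principal}), $q_p$ induces an isomorphism $S_1/S_2\to\OO/p\OO$.
The index of $S_1\cap E$ in $E$ divides $|(\OO/2p\OO)^\times|$, which is prime to $p$.

(ii) Let $U=1+p\OO_p\cong\Z_p^{2n}$.
The natural map $E\otimes\Z_p\to U$ is injective by \cite{Brumer}, and $k$ is $p$-rational if and only if its cokernel is torsion-free (\cite[\S1.1]{MR}).
This happens exactly when $E/E^p\to U/U^p$ is injective.
Now $q_p$ identifies $U/U^p$ with $\OO/p\OO$, and $\dim E/E^p=n-1$.
\end{proof}

For an integer $b$ with $2\leq b<\ell$, let $\mathcal{C}_b$ be the subgroup of $\Q(x)^\times$ generated by $\Phi_1,\ldots,\Phi_b$.
It is also generated by the polynomials $x^v-1$ with $1\leq v\leq b$.
So $f(\zeta)$ is a unit of $\OO[1/\ell]$ for $f\in\mathcal{C}_b$.

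\begin{lemma}\label{ode}
Let $f\in\mathcal{C}_b$ and $R=xf'/f$.
There is $g\in\F_p(x)$ with the following properties.
\begin{itemize}
\item[\textup{(i)}] $g$ is regular at $\infty$, and its poles are roots of $\Phi_1\cdots\Phi_b$ and have order at most $p-1$.
\item[\textup{(ii)}] $g(\zeta)=q_p(f(\zeta))$ in $\OO/p\OO$.
\item[\textup{(iii)}] $xg'(x)=R(x)-R(x^p)$ in $\F_p(x)$.
\end{itemize}
\end{lemma}
\begin{proof}
By additivity we may assume that $f=\Phi_m$ with $m\leq b$.
Let $g$ be the reduction modulo $p$ of
\[
\frac{f(x)^p-f(x^p)}{p}\cdot\frac{1}{f(x^p)}.
\]
Since $p\nmid m$, the monic polynomial $f(x)$ divides $f(x^p)$.
Hence the first factor is a multiple of $f(x)$ in $\Z[x]$, of degree at most $p\deg f$.
As $f$ is separable modulo $p$ and $f(x^p)\equiv f(x)^p$, we obtain (i).
Part (ii) is the definition of $q_p$.
The derivative of $f(x^p)$ vanishes modulo $p$, so that
\[
g'(x)=\frac{f(x)^{p-1}f'(x)-x^{p-1}f'(x^p)}{f(x^p)},
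\]
which gives (iii).
\end{proof}

From here to the end of Section \ref{Hankel} we fix $e\geq1$ multiplicatively independent elements $f_1,\ldots,f_e$ of $\mathcal{C}_b$.
Let $V$ be the product of the distinct $\Phi_m$ which occur in them, and let $s=\deg V$.
We set $f_0=x$ and $R_i=xf_i'/f_i$ for $0\leq i\leq e$.
Then $R_0=1$, and each $VR_i$ is an integral polynomial of degree at most $s$.

We embed $\Q[x]$ in $k[[t]]$ by $x=\zeta+t$, and define the formal power series
\[
L_i=\log\frac{f_i(\zeta+t)}{f_i(\zeta)}\in t\,k[[t]]\qquad(0\leq i\leq e).
\]
Put $\varpi=1-\zeta$ and $t=\varpi\tau$.
Both $x$ and $(x^v-1)/\varpi$, for $1\leq v\leq b$, are units of $\OO[[\tau]]$.
Therefore
\begin{equation}\label{integral}
\frac{dL_i}{d\tau}\in\OO[[\tau]].
\end{equation}
In particular the coefficients of $t,\ldots,t^{p-1}$ in $L_i$ are $p$-integral.

\begin{lemma}\label{relations}
Suppose that $q_p(f_1(\zeta)),\ldots,q_p(f_e(\zeta))$ span a space of dimension at most $e-\rho$, and let $D$ be a positive integer.
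Consider the tuples $(A_0,\ldots,A_e)$ of polynomials in $\F_p[x]$ of degree less than $D$ such that
\begin{equation}\label{modp}
\sum_{i=0}^eA_iL_i\equiv W\pmod{(p,t^p)}
\end{equation}
for some $W\in\F_p[x]$ of degree less than $D$.
They form an $\F_p$-space of dimension at least $\rho D-sp$.
\end{lemma}
\begin{proof}
Let $\mathcal{R}\subset\F_p^e$ be the space of linear relations among the $q_p(f_i(\zeta))$, so that $\dim\mathcal{R}\geq\rho$.
Let $g_i$ be attached to $f_i$ by Lemma \ref{ode}.
For an integer $J\geq0$, let $\mathcal{B}_J$ be the space of $(B_1,\ldots,B_e)\in\mathcal{R}\otimes\F_p[u]$ of degree less than $J$ for which
\[
B_0(u):=-\sum_{i=1}^eB_i(u)R_i(u)
\]
is a polynomial.
This requires that $V$ divide $\sum B_iVR_i$, which amounts to $s$ linear conditions.
Thus $\dim\mathcal{B}_J\geq\rho J-s$.
Also $\deg B_0<J$, since the $R_i$ are regular at $\infty$.

For an element of $\mathcal{B}_J$ put $W_0=\sum_{i=1}^eB_i(x^p)g_i(x)$.
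By Lemma \ref{ode} (iii),
\begin{equation}\label{derivative}
xW_0'(x)=\sum_{i=0}^eB_i(x^p)R_i(x).
\end{equation}
A finite pole of $W_0$ would be a nonzero point and would have order between $1$ and $p-1$.
It would then be a multiple pole of $xW_0'$, whereas the right side of (\ref{derivative}) has only simple finite poles.
So $W_0$ is a polynomial, and its degree is at most $p(J-1)$.
Moreover $W_0(\zeta)=0$ in $\OO/p\OO$, by Lemma \ref{ode} (ii) and the definition of $\mathcal{R}$.

It follows that $\sum_{i=0}^eB_i(x^p)L_i-W_0$, as an element of $(\OO/p\OO)[[t]]/(t^p)$, has constant term zero.
By (\ref{derivative}) its derivative vanishes modulo $t^{p-1}$.
Hence it is zero.

Finally, for $0\leq a<p$ let $J_a$ be the number of integers $j\geq0$ with $a+jp<D$.
Each element of $\mathcal{B}_{J_a}$ gives a solution $A_i=x^aB_i(x^p)$, $W=x^aW_0$ of (\ref{modp}) with degrees less than $D$.
Different values of $a$ involve different exponents modulo $p$, so the resulting spaces form a direct sum.
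Its dimension is at least $\sum_a(\rho J_a-s)=\rho D-sp$.
\end{proof}

\section{Hankel matrices}\label{Hankel}

We now construct one integer that records the relations (\ref{modp}) for many primes at once.
For a positive integer $D$, let $T$ be the least integer such that
\begin{equation}\label{T}
2n(T-e-1)>(e+2)D+(e+1)(s+1).
\end{equation}
Thus $T=(e+2)D/(\ell-1)+O(1)$ as $D\to\infty$.
For $Y\in k[[t]]$ we set
\[
\langle Y\rangle=\mathrm{Tr}_{k/\Q}\,\mathop{\mathrm{Res}}_{t=0}\frac{Y\,dt}{\Phi_\ell(\zeta+t)^T},
\]
which depends only on $Y$ modulo $t^T$.
If $Y\in\Q[x]$, then $\langle Y\rangle$ is the sum of the finite residues of $Y\,dx/\Phi_\ell^T$.
Hence
\begin{equation}\label{coefficient}
\langle Y\rangle=\textrm{the coefficient of $x^{2nT-1}$ in $Y$}\qquad(Y\in\Q[x],\ \deg Y<2nT).
\end{equation}
Let $M_D$ be the rational matrix with entries
\[
\langle x^{j+a}L_i\rangle,
\]
whose rows are indexed by $0\leq j<2nT-D$ and whose columns are indexed by the pairs $(i,a)$ with $0\leq i\leq e$ and $0\leq a<D$.
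It sends a tuple $(A_0,\ldots,A_e)$ of polynomials of degree less than $D$ to the vector $\big(\langle x^j\sum_iA_iL_i\rangle\big)_j$.

\begin{lemma}\label{rank}
The matrix $M_D$ has rank $(e+1)D$.
\end{lemma}
\begin{proof}
Suppose that a nonzero tuple $(A_0,\ldots,A_e)$ over $\Q$ lies in the kernel.
The map $\Q[x]/(\Phi_\ell^T)\to k[[t]]/(t^T)$ is injective, and so it is bijective by comparing dimensions.
Take $A\in\Q[x]$ of degree less than $2nT$ with $A+\sum_iA_iL_i\equiv0\pmod{t^T}$.
Then $\langle x^jA\rangle=0$ for $0\leq j<2nT-D$.
If $\deg A\geq D$, the choice $j=2nT-1-\deg A$ contradicts (\ref{coefficient}).
Hence $\deg A<D$.

Applying $\Gal(k/\Q)$, we see that for each of the $2n$ roots $\xi$ of $\Phi_\ell$ the germ
\[
F_\xi(x)=A(x)+\sum_{i=0}^eA_i(x)L_{i,\xi}(x),\qquad L_{i,\xi}(x)=\log\frac{f_i(x)}{f_i(\xi)},
\]
vanishes to order at least $T$ at $\xi$.
Let $C_1,\ldots,C_h$ be a basis of the $\Q$-span of $A_0,\ldots,A_e$, so that $1\leq h\leq e+1$.
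Let $\Omega$ be the Wronskian of $C_1,\ldots,C_h,F_\xi$.
We have
\[
F_\xi^{(m)}=\sum_iA_i^{(m)}L_{i,\xi}+A^{(m)}+\sum_i\sum_{j=1}^m\binom mjA_i^{(m-j)}\Big(\frac{f_i'}{f_i}\Big)^{(j-1)}.
\]
The first sum can be removed from the determinant by column operations, because each $A_i$ is a constant linear combination of $C_1,\ldots,C_h$.
Therefore $\Omega$ is a rational function independent of $\xi$, and $(xV)^h\Omega$ is a polynomial of degree at most $(h+1)D+h(s+1)$.
This polynomial vanishes to order at least $T-h$ at every $\xi$.
By (\ref{T}) it is zero.

Consequently $F_\xi$ is a linear combination of $C_1,\ldots,C_h$, and so $\sum_iA_iL_{i,\xi}$ is a polynomial.
Analytic continuation around a point $z\in\mathbb{C}$ gives $\sum_i\nu_z(f_i)A_i=0$, where $\nu_z$ denotes the order of vanishing at $z$.
The divisors of $f_0,\ldots,f_e$ on $\mathbb{C}$ are linearly independent.
Hence all the $A_i$ vanish, which is a contradiction.
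\end{proof}

We put $M_D^*=\mathrm{lcm}(1,\ldots,T)\,\ell^{\,T}M_D$.

\begin{lemma}\label{size}
The entries of $M_D^*$ are integers.
If $D$ is large enough, their absolute values are at most $(13.5\,b\ell)^T$.
\end{lemma}
\begin{proof}
We have $\Phi_\ell(\zeta+\varpi\tau)=\varpi^{2n}\tau\,\eta(\tau)$ with $\eta\in\OO[[\tau]]^\times$.
Thus
\[
\mathop{\mathrm{Res}}_{t=0}\frac{x^mL_i\,dt}{\Phi_\ell(\zeta+t)^T}
=\varpi^{1-2nT}\mathop{\mathrm{Res}}_{\tau=0}\frac{x^mL_i\,d\tau}{\tau^T\eta(\tau)^T}.
\]
The first assertion follows from (\ref{integral}) and the equality $\varpi^{2n}\OO=\ell\OO$.

For the second, let $0\leq m<2nT$ and write
\[
\langle x^mL_i\rangle=\sum_{\Phi_\ell(\xi)=0}\frac{1}{2\pi\sqrt{-1}}\oint_{|x-\xi|=1/(b\ell)}\frac{x^mL_{i,\xi}(x)}{\Phi_\ell(x)^T}\,dx.
\]
This is legitimate because a root of unity of order at most $b$ lies at distance at least $4/(b\ell)$ from $\xi$.
On these circles the $L_{i,\xi}$ are bounded independently of $D$, and $|x|^m\leq\exp(T/b)\leq\exp(T/2)$.
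The binomial expansion gives
\[
|x^\ell-1|\geq\frac1b-\Big(\exp(1/b)-1-\frac1b\Big)\geq\frac{0.7}{b},
\]
while $|x-1|\leq2.1$.
So $|\Phi_\ell(x)|\geq1/(3b)$.
By the prime number theorem $\mathrm{lcm}(1,\ldots,T)=\exp(T+o(T))$.
It remains to note that $3\exp(3/2)<13.5$.
\end{proof}

\begin{theorem}\label{density}
Let $f_1,\ldots,f_e\in\mathcal{C}_b$ and $s$ be as above, and let $\rho$ be an integer with $1\leq\rho\leq(e+1)/2$.
Let $P$ be the set of primes $p$ for which $q_p(f_1(\zeta)),\ldots,q_p(f_e(\zeta))$ span an $\F_p$-space of dimension at most $e-\rho$.
Then
\[
\ud(P)\leq\frac{4(e+1)(e+2)}{\rho^2}\cdot\frac{s\log(18b\ell)}{\ell-1}.
\]
In particular, if $f\in\mathcal{C}_b$ is non-constant and has $s$ distinct zeros and poles in $\mathbb{C}$, then
\begin{equation}\label{single}
\ud\{p\mid q_p(f(\zeta))=0\}\leq\frac{24\,s\log(18b\ell)}{\ell-1}.
\end{equation}
\end{theorem}
\begin{proof}
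Let $X$ be large and take $D=\lceil2sX/\rho\rceil$.
By Lemma \ref{rank}, $M_D^*$ has a nonzero minor $\Delta$ of order $(e+1)D$.
Since $D=O(T)$, Lemma \ref{size} gives
\[
1\leq|\Delta|\leq\big((e+1)D\,(13.5\,b\ell)^T\big)^{(e+1)D}\leq(14b\ell)^{(e+1)DT}.
\]

Let $p\in P$ with $T\leq p\leq X$.
Lift a solution of (\ref{modp}) to integral polynomials of degree less than $D$.
Since $\Phi_\ell(\zeta+t)/t$ is a unit of $\OO[1/\ell][[t]]$, we get from (\ref{coefficient})
\[
\Big\langle x^j\sum_iA_iL_i\Big\rangle\equiv\langle x^jW\rangle=0\pmod p\qquad(0\leq j<2nT-D).
\]
So, by Lemma \ref{relations}, the kernel of $M_D^*$ modulo $p$ has dimension at least $\rho D-sp\geq\rho D/2$.
The square submatrix that defines $\Delta$ contains all the columns, and so it has at least this many elementary divisors divisible by $p$.
Therefore
\[
\frac{\rho D}{2}\sum_{p\in P,\ T\leq p\leq X}\log p\leq\log|\Delta|\leq(e+1)DT\log(14b\ell).
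\]
The sum of the logarithms of the primes below $T$ is $T+o(T)$, and $2(e+1)/\rho\geq4$.
Hence
\[
\sum_{p\in P,\ p\leq X}\log p\leq\frac{2(e+1)T}{\rho}\Big(\log(14b\ell)+\frac14+o(1)\Big).
\]
Here $14\exp(1/4)<18$ and $T\sim2(e+2)sX/(\rho(\ell-1))$.
Dividing by $X$ and letting $X\to\infty$ proves the first inequality.
The second is the case $e=\rho=1$.
\end{proof}

\section{Units of cyclotomic fields}\label{Units}

\begin{theorem}\label{all}
For every prime $\ell\geq5$ and every integer $r$ with $1\leq r\leq n$,
\[
\ud\{p\mid d_\ell(p)<r\}\leq\frac{8(4r^2-1)\log(36r\ell)}{\ell-1}.
\]
\end{theorem}
\begin{proof}
Apply Theorem \ref{density} to $\Phi_2,\ldots,\Phi_{2r}$, with $e=2r-1$, $b=2r$, $\rho=r$ and $s\leq r(2r-1)$.
The values of these polynomials at $\zeta$ are cyclotomic units.
So if $d_\ell(p)<r$, their Fermat quotients span a space of dimension at most $r-1=e-\rho$.
\end{proof}

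To pass beyond $\sqrt\ell$ we use the action of the cyclic group $G=(\Z/\ell\Z)^\times/\{\pm1\}$ of order $n$.
It acts on the subspace $(\OO/p\OO)^+$ fixed by complex conjugation.
This subspace contains $q_p(u)$ whenever $u/\overline u$ is a root of unity, and so it contains $q_p(E)$ and all $q_p(\zeta^a-1)$ with $\ell\nmid a$.
Let $w=\omega(n)$, choose $\gamma_1,\ldots,\gamma_w\in G$ whose orders are the distinct prime factors of $n$, and set
\[
\theta=(1-\gamma_1)\cdots(1-\gamma_w)\in\Z[G].
\]

\begin{lemma}\label{orbit}
If $q_p(E)$ contains a nonzero element of $\theta(\OO/p\OO)^+$, then $d_\ell(p)\geq\ord_n(p)$.
\end{lemma}
\begin{proof}
Since $p\nmid n$, the space $\overline{\F}_p\otimes(\OO/p\OO)^+$ is the direct sum of its eigenspaces for the characters $\chi:G\to\overline{\F}_p^\times$.
If $\chi$ is not injective, it is trivial on some $\gamma_j$, and $\theta$ kills its eigenspace.
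So the $G$-submodule $\overline{\F}_p\otimes q_p(E)$ contains a character $\chi$ of order $n$.
Being defined over $\F_p$, it contains all the characters $\chi^{p^j}$, and there are $\ord_n(p)$ of these.
\end{proof}

\begin{theorem}\label{order}
Let $\ell\geq5$ be a prime and $m=2^{\omega(n)}$.
Then
\[
\ud\{p\mid d_\ell(p)<\ord_n(p)\}\leq\frac{60\,m\log(5\ell)}{\ell^{1/m}}.
\]
\end{theorem}
\begin{proof}
For $I\subset\{1,\ldots,w\}$ let $a_I\in\Z$ represent $\prod_{j\in I}\gamma_j$.
These $m$ elements of $G$ are distinct, since their orders are.
The lattice $\Z\,(a_I)_I+\ell\Z^m$ has index $\ell^{m-1}$ in $\Z^m$.
By Minkowski's theorem it contains a nonzero vector $(v_I)_I$ with $|v_I|\leq\ell^{1-1/m}<\ell$ for all $I$.
Hence there is an integer $c$ prime to $\ell$ such that $v_I\equiv ca_I\pmod\ell$ for all $I$.
In particular the $|v_I|$ are distinct positive integers.
Let $b$ be the largest of them, so that $2\leq b<\ell$, and put
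\[
f(x)=\prod_I\big(x^{|v_I|}-1\big)^{(-1)^{|I|}}\in\mathcal{C}_b.
\]
Then $f$ is non-constant, because $\Phi_b$ divides exactly one of the polynomials $x^{|v_I|}-1$.
It has at most $m\ell^{1-1/m}$ distinct zeros and poles in $\mathbb{C}$.
The exponents add up to zero, so $f(\zeta)\in E$, and
\[
q_p(f(\zeta))=\theta\,q_p(\zeta^c-1).
\]
By Lemma \ref{orbit}, $d_\ell(p)<\ord_n(p)$ forces $q_p(f(\zeta))=0$.
The theorem follows from (\ref{single}), because $\log(18b\ell)\leq2\log(5\ell)$ and $\ell/(\ell-1)\leq5/4$.
\end{proof}

We need three facts about the factorization of $\ell-1$.

\begin{proposition}\label{analytic}
\begin{itemize}
\item[\textup{(i)}] The primes $\ell$ with $\omega(\ell-1)\leq1.1\log\log\ell$ have density one.
\item[\textup{(ii)}] For large $X$ and $Z\geq(\log\log X)^3$, at most $X\exp(-0.69(Z\log Z)^{1/3})$ positive integers $m\leq X$ satisfy $\lambda(m)\leq m\exp(-Z)$.
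\item[\textup{(iii)}] There are $\gg X/(\log X)^2$ primes $\ell\leq X$ for which $n$ is either a prime or a product of two primes, each at least $n^{1/4}$.
\end{itemize}
\end{proposition}
\begin{proof}
See \cite{Erdos}, \cite[Theorem 5]{FPS} and \cite[Lemma 1]{HB86}, respectively.
\end{proof}

\begin{corollary}\label{almost}
There is a set $\mathcal{L}$ of primes of density one such that, for every $\varepsilon>0$,
\[
\lim_{\ell\in\mathcal{L},\ \ell\to\infty}\ud\{p\mid d_\ell(p)<\ell^{1-\varepsilon}\}=0.
\]
\end{corollary}
\begin{proof}
Let $\mathcal{L}$ consist of the primes $\ell$ with
\[
\omega(n)\leq1.1\log\log\ell\quad\textrm{and}\quad\lambda(n)\geq n\exp(-(\log\log\ell)^5).
\]
It has density one by Proposition \ref{analytic} (i) and (ii), where we take $Z=(\log\log X)^4$.
For $\ell\in\mathcal{L}$ we have $2^{\omega(n)}\leq(\log\ell)^{0.77}$, and so the bound of Theorem \ref{order} tends to $0$.

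The group $(\Z/n\Z)^\times$ maps onto a cyclic group of order $\lambda(n)$.
In that group the elements of order $\lambda(n)/j$ have proportion at most $1/j$.
By the prime number theorem for progressions, the primes $p$ with $\ord_n(p)<\lambda(n)\ell^{-\varepsilon/2}$ thus have density at most $\ell^{-\varepsilon/2}$ times the number of divisors of $\lambda(n)$.
This tends to $0$ as well.
Finally $\lambda(n)\ell^{-\varepsilon/2}\geq\ell^{1-\varepsilon}$ for large $\ell\in\mathcal{L}$.
\end{proof}

\begin{corollary}\label{linear}
There are an absolute constant $c>0$ and infinitely many primes $\ell$ such that $\ld\{p\mid d_\ell(p)\geq c\ell\}>0$.
\end{corollary}
\begin{proof}
Consider the primes $\ell\in[X^{9/10},X]$ of Proposition \ref{analytic} (iii).
If $n=n_1n_2$ with primes $n_1\leq n_2$, then $X^{1/5}\leq n_1\leq X^{1/2}$, and $\lambda(n)=\phi(n)/g$ where $g=\gcd(n_1-1,n_2-1)$.
We count those with a given $g$.

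Let $g\leq X^{1/10}$.
For a fixed $n_1$, the upper bound sieve (\cite[Theorem 2.3]{HR}) shows that $1+gj$ and $2n_1(1+gj)+1$ are both prime for
\[
\ll\frac{X}{gn_1(\log X)^2}\Big(\frac{g}{\phi(g)}\Big)^2
\]
integers $j\leq X/(gn_1)$.
By the Brun--Titchmarsh inequality, the sum of $1/n_1$ over the primes $n_1\equiv1\pmod g$ in our range is $\ll1/\phi(g)$.
So $g$ occurs for $\ll g\,\phi(g)^{-3}X/(\log X)^2$ primes $\ell$, and $\sum_g g\,\phi(g)^{-3}$ converges.
Counting all pairs $(i,j)$ of positive integers with $g^2ij\leq X$, we see that the values $g>X^{1/10}$ together occur $\ll X^{9/10}\log X$ times.
Hence there are $c>0$ and infinitely many $\ell$ with $\omega(n)\leq2$ and $\lambda(n)\geq c\ell$.

For such $\ell$, the primes $p$ with $\ord_n(p)=\lambda(n)$ have density at least $\phi(\lambda(n))/\lambda(n)\gg1/\log\log\ell$.
Theorem \ref{order} excludes only a set of upper density $O(\ell^{-1/4}\log\ell)$.
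\end{proof}

When $n$ is prime, a single Frobenius orbit can contain all the nontrivial characters of $G$, and we reach the conjectured rank.

\begin{theorem}\label{safe}
Suppose that $\ell$ and $n=(\ell-1)/2$ are both prime.
Then
\[
\ld\{p\mid d_\ell(p)=n-1\}\geq\kappa_\ell=\frac{\phi(n-1)}{n-1}-\frac{24\log(36\ell)}{\ell-1}.
\]
Moreover, $\kappa_\ell>0$ whenever $\ell\geq587$.
\end{theorem}
\begin{proof}
We may take for $\gamma_1$ the class of $2$, and then $q_p(1+\zeta)=-\theta\,q_p(\zeta-1)$.
By Lemma \ref{orbit}, $d_\ell(p)=n-1$ if $q_p(1+\zeta)\neq0$ and $p$ is a primitive root modulo $n$.
The second condition holds for a set of primes of density $\phi(n-1)/(n-1)$.
By (\ref{single}) with $f=x+1$, $s=1$ and $b=2$, the first fails on a set of upper density at most $24\log(36\ell)/(\ell-1)$.
This proves the inequality.

We turn to the sign of $\kappa_\ell$.
If $\ell\geq4000$, then
\[
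\frac{\phi(n-1)}{n-1}\geq\frac{1}{\omega(n-1)+1}\geq\frac{1}{\log_2\ell}>\frac{24\log(36\ell)}{\ell-1}.
\]
Indeed, $24\log(36y)\log_2y/(y-1)$ decreases for $y\geq4000$ and is less than $0.86$ at $y=4000$.
If $800<\ell<4000$, then $n\equiv2\pmod3$, and so $n-1<2000$ has at most four distinct prime factors, none equal to $3$.
Hence
\[
\frac{\phi(n-1)}{n-1}\geq\frac12\cdot\frac45\cdot\frac67\cdot\frac{10}{11}>0.31>\frac{24\log28800}{799}>\frac{24\log(36\ell)}{\ell-1}.
\]
The remaining cases are $\ell=587$ and $\ell=719$, which appear in the table below.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(i)] The following table gives some values of $\kappa_\ell$, rounded down.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$\ell$&587&719&1019&2039&10007\\
\hline
$n-1$&$2^2\cdot73$&$2\cdot179$&$2^2\cdot127$&$2\cdot509$&$2\cdot41\cdot61$\\
\hline
$\kappa_\ell$&0.085&0.157&0.248&0.367&0.449\\
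\hline
\end{tabular}
\end{center}
\item[(ii)] Suppose that $p$ does not divide the class number of $k$, so that $q_p(E)$ is spanned by the Fermat quotients of cyclotomic units.
By Leopoldt's formula (\cite[Theorem 5.18]{Washington}), $d_\ell(p)$ is then the number of nontrivial even characters $\chi$ modulo $\ell$ for which $L_p(1,\chi)$ is a $p$-adic unit.
The results of this section can therefore be read as non-vanishing theorems for these values modulo $p$.
\end{itemize}
\end{remark}

\section{Construction of ray class fields}\label{Construction}

Let $z_\ell$ be the CM-point of \cite[\S6]{KY} in the Siegel upper half-space of degree $n$.
It corresponds to a principally polarized abelian variety with complex multiplication by $\OO$, of the primitive CM-type $\{\varphi_1,\ldots,\varphi_n\}$.
The reflex field is $k$, and the reflex norm and its additive analogue are
\[
\varphi^*(a)=\prod_{i=1}^na^{\varphi_i^{-1}},\qquad\varphi^+(a)=\sum_{i=1}^na^{\varphi_i^{-1}}.
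\]
Let $\mathcal{F}_N$ be the field of Siegel modular functions of level $N$ with Fourier coefficients in $\Q(e^{2\pi i/N})$, and put
\[
\mathcal{H}(N)=k\big(F(z_\ell)\mid F\in\mathcal{F}_N\textrm{ is finite at }z_\ell\big).
\]

\begin{proposition}[Shimura]\label{reciprocity}
The extension $\mathcal{H}(N)/k$ is abelian of conductor dividing $N$.
The Artin symbol of an ideal $\mathfrak{a}$ prime to $N$ is trivial on $\mathcal{H}(N)$ if and only if $\varphi^*(\mathfrak{a})=(\alpha)$ for some $\alpha\in k^\times$ with $\alpha\overline\alpha=N_{k/\Q}(\mathfrak{a})$ and $\alpha\equiv1\pmod N$.
\end{proposition}
\begin{proof}
See \cite[\S16 and \S26]{Shimura}, and \cite[Theorem 2.5]{Streng} for this formulation.
\end{proof}

Let $N_\ell$ be the $n\times n$ matrix whose $(i,j)$ entry is $1$ if $ij$ is congruent to one of $1,\ldots,n$ modulo $\ell$, and $0$ otherwise.
This is the Demjanenko matrix.
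The non-vanishing of its determinant, conjectured in \cite[Remark 4.7]{KY}, goes back to Hazama (\cite{Hazama}).
We recall the argument.

\begin{lemma}\label{Demjanenko}
We have $2^{n-1}\det(N_\ell)=\pm\prod_{\chi}\sum_{i=1}^n\chi(i)\neq0$, where $\chi$ runs over the odd characters modulo $\ell$.
\end{lemma}
\begin{proof}
The first row of $N_\ell$ consists of ones.
Double each of the other rows and subtract the first row from it.
We get the matrix $[\epsilon(ij)]$, where $\epsilon$ is the odd function modulo $\ell$ which equals $1$ on $1,\ldots,n$.
It sends the vector $(\chi(j))_j$ to $\sum_{a=1}^n\chi(a)$ times $(\overline\chi(i))_i$, and this gives the formula.
Finally $\sum_{a=1}^n\chi(a)=(\overline\chi(2)-2)B_{1,\chi}$, which is nonzero for odd $\chi$ (\cite[Chapter 4]{Washington}).
\end{proof}

The next statement is a variant of \cite[Corollary 4.6]{KY}.

\begin{theorem}\label{tower}
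Suppose that $p$ does not divide $|(\OO/2\OO)^\times|\det(N_\ell)$.
Then
\[
[k_2:k_1\mathcal{H}(2p^2)]=p^{\,n-1-d_\ell(p)}.
\]
If $d_\ell(p)=n-1$, then for every $\mu\geq1$
\[
k_\mu=k_1\mathcal{H}(2p^\mu)\quad\textrm{and}\quad\Gal(k_\mu/k_1)\cong(\Z/p^{\mu-1}\Z)^{n+1}.
\]
\end{theorem}
\begin{proof}
Since $p\nmid2n$, we have $\OO_p=\Z_p\oplus\OO^0\oplus\OO^-$.
Here $\OO^0$, of rank $n-1$, consists of the elements of trace zero fixed by complex conjugation, and $\OO^-$ consists of the elements negated by it.
The map $\varphi^+$ is multiplication by $n$ on $\Z_p$ and is zero on $\OO^0$.
It is an automorphism of $\OO^-$ by Lemma \ref{Demjanenko}.

Let $\Lambda=p^{-1}\log_p:S_1\to\OO_p$.
It induces isomorphisms $S_1/S_\mu\cong\OO_p/p^{\mu-1}\OO_p$, and $\Lambda\circ\varphi^*=\varphi^+\circ\Lambda$.
The $\Z_p$-span $\mathcal{E}$ of $\Lambda(S_1\cap E)$ lies in $\OO^0$.
Its image in $\OO^0/p\OO^0$ has dimension $d_\ell(p)$, by (\ref{principal}) and Lemma \ref{dictionary} (i).
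Class field theory gives
\[
\Gal(k_\mu/k_1)\cong S_1/S_\mu(S_1\cap E)\cong\OO_p/(\mathcal{E}+p^{\mu-1}\OO_p).
\]

Let $a\in S_1$, and apply Proposition \ref{reciprocity} with $\mathfrak{a}=(a)$ and $N=2p^\mu$.
For $\alpha$ as in that proposition, $\alpha/\varphi^*(a)$ is a root of unity congruent to $1$ modulo $p$, and so it equals $1$.
Thus the Artin symbol of $(a)$ fixes $\mathcal{H}(2p^\mu)$ if and only if $\varphi^*(a)\in S_\mu$, that is, if and only if $\Lambda(a)\in\OO^0+p^{\mu-1}\OO_p$.
Therefore
\[
\Gal\big(k_\mu/k_1\mathcal{H}(2p^\mu)\big)\cong\OO^0/(\mathcal{E}+p^{\mu-1}\OO^0).
\]
For $\mu=2$ this is the first assertion.
If $d_\ell(p)=n-1$, then $\mathcal{E}=\OO^0$ by Nakayama's lemma, and the rest follows.
\end{proof}

\begin{corollary}\label{final}
Let $\ell\geq587$ be a prime such that $n=(\ell-1)/2$ is prime.
There is a set of primes $p$, of lower density at least $\kappa_\ell>0$, for which all of the following hold.
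\begin{itemize}
\item[\textup{(i)}] $\dim_{\F_p}(H_1/S_2)=n-1$, and $K_\mu=k_{\mu+1}$ for all $\mu\geq1$.
\item[\textup{(ii)}] For all $\mu\geq1$, the ray class field of $k$ modulo $2p^\mu$ is
\[
k_\mu=k_1\big(F(z_\ell)\mid F\in\mathcal{F}_{2p^\mu}\textrm{ is finite at }z_\ell\big).
\]
\item[\textup{(iii)}] $k$ is $p$-rational.
That is, the Galois group of its maximal pro-$p$ extension unramified outside $p$ is a free pro-$p$ group, of rank $n+1$.
\end{itemize}
\end{corollary}
\begin{proof}
From the set of Theorem \ref{safe}, remove the primes which divide the class number of $k$ or the integer $|(\OO/2\OO)^\times|\det(N_\ell)$.
There are finitely many of these by Lemma \ref{Demjanenko}.
Then (i) follows from Lemma \ref{dictionary} (i) and \cite[Corollary 4.6]{KY}, (ii) from Theorem \ref{tower}, and (iii) from Lemma \ref{dictionary} (ii).
\end{proof}

\end{document}
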